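\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Escr}{\mathscr{E}}
\newcommand{\Tscr}{\mathscr{T}}
\newcommand{\Ascr}{\mathscr{A}}
\newcommand{\Hscr}{\mathscr{H}}
\newcommand{\Lscr}{\mathscr{L}}
\newcommand{\cov}{\widetilde{\Sigma}}

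\title{Invariant subvarieties in moduli spaces\\ of representations of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any closed oriented surface of genus $\geq 2$ and any semisimple group, we prove that the representations of the surface group whose mapping class group orbit is not Zariski dense form a proper algebraic subset. For a compact semisimple group, every orbit outside this subset is dense. We also show that algebraic subgroups do not account for this subset: in every genus, there are Zariski dense representations whose orbits are neither finite nor Zariski dense. Some of them have dense image in $\PU(n,n)$ and an infinite relatively compact orbit.
\end{abstract}

\section{Introduction}

Let $\pi$ be the fundamental group of a closed oriented surface and let $G$ be a semisimple group. Varieties of representations of surface groups are the motivating examples for the representation algebras of Massuyeau and Turaev \cite{MT}, who derive the Atiyah--Bott--Goldman bracket \cite{AB,Go1} from intersections of loops. The mapping class group acts on the moduli space of representations $\pi\to G$ by automorphisms of this bracket. Goldman asked which representations in a compact group have a dense orbit \cite[Problem 2.7]{Go3}. The algebraic counterpart of this problem is to describe the invariant subvarieties of the moduli space, see \cite[Section 6.4]{Lit}.

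We prove two theorems on these questions. The first one (Theorem~\ref{main}) holds for every $G$ and every genus $g\geq 2$. It says that the representations whose orbit is not Zariski dense form a proper Zariski closed subset $\Escr$ of the representation variety. In particular, there are only finitely many maximal invariant subvarieties, and the finite orbits are not Zariski dense. A representation in the compact form of $G$ has a dense orbit if and only if it lies outside $\Escr$, and the symplectic volume is the only invariant probability measure vanishing on $\Escr$. So, the density of an orbit is decided by finitely many polynomials.

The obvious points of $\Escr$ are the representations in proper algebraic subgroups and the representations whose conjugacy class has a finite orbit. Our second theorem (Theorem~\ref{exotic}) shows that there are others. For every $g\geq 2$, we construct an invariant subvariety of dimension $2+4^g(2g-2)$ in the moduli space for $\PGL_N$, $N=4^g(2g-1)$, whose very general point has Zariski dense image. It contains dense representations in $\PU(N/2,N/2)$ which send all simple loops to elliptic elements and have infinite relatively compact orbits.

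The action is ergodic for compact groups by Goldman \cite{Go2} and Pickrell--Xia \cite{PiX}, and Zariski dense orbits were constructed in \cite{KPS}. These results concern almost all orbits. Individual orbits were described by Previte--Xia \cite{PrX} for $\operatorname{SU}(2)$, and in \cite{BGMW,GT} for $\operatorname{SL}_2$. Representations of rank $<\sqrt{g+1}$ with a finite orbit have finite image \cite{LL}, while this fails in large rank \cite{BKMS,LL}. For free groups of large rank, see \cite{CDM}. Non-unitary representations with infinite bounded orbits are known on punctured spheres \cite{DT}; see \cite{Ma} for a discussion of the higher rank examples, all of genus~$0$. The closest analogues of our first theorem are the finiteness theorems of Eskin--Filip--Wright \cite{EFW} in Teichm\"uller dynamics and of Cantat--Dujardin \cite{CD} for projective surfaces.

The passage from Dehn twists to Hamiltonian twist flows is Goldman's idea \cite{Go1,Go2}, and torsion points are used to control finite orbits in \cite{BGS,CD}. In higher rank, a Dehn twist may generate any one of infinitely many subtori of its twist torus. We treat all these subtori at once, by showing that their Lie algebras are transported from one simple loop to another by orthogonal projections, and that this transport has large holonomy. Our examples are obtained from the Atiyah--Kodaira construction \cite{At,Ko} by inserting a varying local system of rank one, in the manner of Katz's middle convolution \cite{Ka2}. For related monodromy computations with finite coefficients, see \cite{ST,LLS}.

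Section~\ref{prelim} collects the background. In Section~\ref{open} we establish three generic properties of representations, from which the first theorem is deduced in Section~\ref{exceptional}. The examples are constructed in Section~\ref{construction} and studied in Section~\ref{study}.

In all that follows, $\Sigma$ is a closed connected oriented surface of genus $g\geq 2$ with base point $\ast$, and $\pi=\pi_1(\Sigma,\ast)$. The letter $\Gamma$ denotes the mapping class group of $(\Sigma,\ast)$, viewed as a group of automorphisms of $\pi$. Algebraic varieties are complex.

\section{Preliminaries}\label{prelim}

We fix the notation for representation varieties and twists.

\subsection{Representation varieties}\label{varieties}

Let $G$ be a connected semisimple algebraic group with Lie algebra $\fg$. Let $K$ be a maximal compact subgroup of $G$, and let $T$ be the complexification of a maximal torus of $K$. We denote by $\fg_i$ the simple ideals of $\fg$ and by $G_i$ the corresponding adjoint quotients of $G$.

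Fix a connected component $R$ of $\Hom(\pi,G)$. It is irreducible \cite{Li}, and $\Gamma$ acts on it by precomposition. The representations with finite centralizer form a smooth Zariski open subset $R^*$ of $R$. The set $R_K=R\cap\Hom(\pi,K)$ is non-empty and connected, and $R_K^*=R_K\cap R^*$ is dense in it, see \cite{Ra}. Moreover, $R_K^*$ is a totally real analytic submanifold of $R^*$ of real dimension $\dim R$. Hence a proper subvariety of $R$ meets $R_K^*$ in a set of Lebesgue measure zero.

The Atiyah--Bott--Goldman volume on $R_K/K$ is finite. With the Haar measure of $K$, it determines a $\Gamma$-invariant probability measure $\mu_0$ on $R_K$ in the Lebesgue class of $R_K^*$. The theorem of Pickrell and Xia \cite[Theorem 0.1]{PiX} says that \emph{$\Gamma$ acts ergodically on $(R_K,\mu_0)$}. Therefore almost every $\Gamma$-orbit is dense in $R_K$, and so is Zariski dense in $R$.

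\subsection{Regular elements}

We call $u\in G$ \emph{regular} if its centralizer $T_u$ is a maximal torus. Such elements form a dense Zariski open subset of $G$, over which the tori $T_u$ form a smooth family. We write $\ft_u$ for the Lie algebra of $T_u$ and $E_u:\fg\to\ft_u$ for the projection orthogonal with respect to the Killing form.

Near any regular element we can write $u=h\theta h^{-1}$, where $h\in G$ and $\theta\in T$ are analytic functions of $u$. The same holds in $K$, with $h\in K$ and $\theta\in T\cap K$. Differentiating, we get
\begin{equation}\label{diff}
u^{-1}du=(\Ad_{u^{-1}}-1)(dh\,h^{-1})+\Ad_h(\theta^{-1}d\theta),
\end{equation}
and consequently
\begin{equation}\label{eigen}
E_u(u^{-1}du)=\Ad_h(\theta^{-1}d\theta).
\end{equation}

\subsection{Handles and twists}\label{handles}

A \emph{marking} is a system $m=(a,b,a_2,b_2,\dots,a_g,b_g)$ of generators of $\pi$ with defining relation $[a,b]\prod_{i\geq 2}[a_i,b_i]=1$, where $[a,b]=aba^{-1}b^{-1}$. We write $a=a_m$ and call the pair $(a,b)$ a \emph{handle}. If $(a,b)$ is a handle, then so are $(b,a)$ and $(a,ba^j)$ for $j\in\ZZ$. For any handle, the map
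\begin{equation}\label{onto}
R\longrightarrow G^2,\quad \rho\longmapsto(\rho(a),\rho(b))
\end{equation}
is surjective. Indeed, $g\geq 2$ and every element of the universal cover of $G$ is a commutator \cite{Re}.

If $\rho(a)$ is regular and $z\in T_{\rho(a)}$, we define the \emph{twist} $\tau_m(\rho,z)\in R$ by replacing $\rho(b)$ with $\rho(b)z$ and keeping the images of the other generators. The Dehn twist $D_m\in\Gamma$ carries $b$ to $ba$ and fixes the other generators, so that
\begin{equation}\label{dehn}
\rho\circ D_m^j=\tau_m(\rho,\rho(a)^j)\quad\text{for all } j\in\ZZ.
\end{equation}
We need two standard facts, see \cite[Chapter 4]{FM}. The twists $D_m$ generate $\Gamma$. Any two non-separating simple closed curves are joined by a chain of simple closed curves in which consecutive terms meet once, and thus are represented by a handle.

\section{Three open conditions}\label{open}

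Each lemma of this section provides a Zariski open condition on a representation.

\subsection{Projections between Cartan subalgebras}

\begin{lemma}\label{holonomy}
For all $(u,v)$ in a non-empty Zariski open subset of $G^2$, the elements $u,v,vu$ are regular, and every subspace of $\ft_u$ stable under both $E_uE_v$ and $E_uE_{vu}$ is a sum of some of the spaces $\ft_u\cap\fg_i$.
\end{lemma}

\begin{proof}
The two operators belong to the algebra $\bigoplus_i\End(\ft_u\cap\fg_i)$. The condition that they generate this algebra is Zariski open, and it implies our claim. So, it is enough to find one pair satisfying it.

Let $\ft$ be the Lie algebra of $T$ and let $E:\fg\to\ft$ be the orthogonal projection. Let $\alpha_j$ be the simple roots, with root vectors $X_{\pm j}$ and coroots $H_j=[X_j,X_{-j}]$. Pick $t,u\in T$ such that $t,u,tu$ are regular, and set $v=t\exp(\varepsilon Y)$ where $Y=\sum_j(X_j+X_{-j})$. For small $\varepsilon$, we have $\ft_v=\Ad_{\exp W}(\ft)$ with $W\in\ft^\perp$ small. By \eqref{diff},
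$$
W=\varepsilon\sum_j\Big(\frac{X_j}{\alpha_j(t)^{-1}-1}+\frac{X_{-j}}{\alpha_j(t)-1}\Big)+O(\varepsilon^2).
$$
On $\ft$ we have $E\Ad_{\exp(\pm W)}=1+\frac12E\operatorname{ad}_W^2+O(\varepsilon^3)$. Since $E_u=E$ and $E_v=\Ad_{\exp W}E\Ad_{\exp(-W)}$, the restriction of $E_uE_v$ to $\ft$ is $1+\varepsilon^2Q(t)+O(\varepsilon^3)$, where
$$
Q(t)(H)=\sum_j\frac{2\,\alpha_j(H)}{2-\alpha_j(t)-\alpha_j(t)^{-1}}\,H_j .
$$
The same computation for $vu=tu\exp(\varepsilon\Ad_{u^{-1}}Y)$ gives $1+\varepsilon^2Q(tu)+O(\varepsilon^3)$.

In the basis $(H_j)$, the operator $Q(t)$ is an invertible diagonal matrix times the Cartan matrix. For general $u$, the matrix $Q(tu)Q(t)^{-1}$ is diagonal with distinct entries. Then the algebra generated by $Q(t)$ and $Q(tu)$ contains all diagonal matrices and the Cartan matrix. Hence it contains both matrix units attached to each edge of the Dynkin diagram, and so it is $\bigoplus_i\End(\ft\cap\fg_i)$. By openness, $(u,v)$ is as required for small $\varepsilon\neq0$.
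\end{proof}

\subsection{Elements of finite order}

We use Laurent's theorem \cite{La}: an irreducible subvariety of an algebraic torus in which the torsion points are Zariski dense is a translate of a subtorus by a torsion point.

\begin{lemma}\label{torsion}
Let $H$ be a connected simple algebraic group. For large $q$, the set of pairs $(u,v)\in H^2$ such that $v,vu,\dots,vu^q$ all have finite order is not Zariski dense in $H^2$.
\end{lemma}

\begin{proof}
Suppose that this set is dense for a given $q$. Let $Y$ be the variety of pairs $(u,v)$ endowed with an ordering of the eigenvalues of $\Ad(vu^j)$ for each $j=0,\dots,q$. The projection $Y\to H^2$ is finite and surjective. Therefore $Y$ has an irreducible component $Y_0$ which maps onto $H^2$ and in which the points whose eigenvalues are all roots of unity are dense. The eigenvalues define a morphism from $Y_0$ to a torus. By Laurent's theorem, its image lies in a torsion translate of a subtorus of dimension $\leq 2\dim H$. Thus, for \emph{every} $(u,v)\in H^2$, these eigenvalues generate a subgroup of $\CC^*$ of rank $\leq 2\dim H$.

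Let $u,v$ be the images of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ under a root homomorphism $\operatorname{SL}_2\to H$. Then $\Ad(vu^j)$ has the eigenvalue $\eta_j^2$, where $\eta_j+\eta_j^{-1}=j+2$. For $j\geq1$, the number $\eta_j$ has infinite order and norm $1$ in the quadratic field $\QQ(\sqrt{j(j+4)})$. Infinitely many fields occur, since an odd prime $j$ ramifies in the $j$-th field. Numbers $\eta_j$ from distinct fields are multiplicatively independent, because the Galois group acts on them in $\overline{\QQ}^*\otimes\QQ$ through distinct characters. Hence $q$ is bounded.
\end{proof}

\subsection{Iterated twists}

Let $w=(m_1,\dots,m_k)$ be a finite sequence of markings. For $\rho\in R$, let $F_w(\rho)$ be the variety of sequences $(z_1,\dots,z_k)\in G^k$ for which the twists
$$
\rho_1=\tau_{m_1}(\rho,z_1),\quad \rho_2=\tau_{m_2}(\rho_1,z_2),\quad\dots,\quad\rho_k=\tau_{m_k}(\rho_{k-1},z_k)
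$$
are successively defined. Let $\tau_w:F_w(\rho)\to R$ carry such a sequence to $\rho_k$. The varieties $F_w(\rho)$ are the fibers of a morphism $F_w\to R$, obtained by repeatedly passing to an open subset and to a smooth family of tori over it. Hence this morphism is smooth and its non-empty fibers are irreducible.

\begin{lemma}\label{dominant}
There is a sequence $w$ such that $\tau_w:F_w(\rho)\to R$ is dominant for all $\rho$ in a non-empty Zariski open subset of $R$.
\end{lemma}

\begin{proof}
By Section~\ref{varieties} and \eqref{onto}, there is $\rho\in R$ with Zariski dense orbit such that $\rho(a_m)$ is regular for all markings $m$. Let $Y_w$ be the Zariski closure of $\tau_w(F_w(\rho))$; it is irreducible. Using trivial twists on one of the two parts of a concatenation $ww'$, we see that $Y_{ww'}$ contains $Y_{w'}$ and a dense subset of $Y_w$. So, a variety $Y_w$ of maximal dimension contains all the others. By \eqref{dehn}, it contains the orbit of $\rho$. Thus $Y_w=R$.

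Fix this $w$. The points of $F_w$ at which the differential of $\tau_w$ along the fiber has rank $\dim R$ form a Zariski open set, which is non-empty by generic smoothness. Its image under the smooth morphism $F_w\to R$ is the required open subset.
\end{proof}

For $\rho\in R_K$, the set $F^K_w(\rho)=F_w(\rho)\cap K^k$ is a totally real analytic submanifold of $F_w(\rho)$ of maximal dimension. Hence it meets every proper subvariety in a set of measure zero. We deduce the following.

\begin{lemma}\label{real}
If $\rho\in R_K$ and $\tau_w:F_w(\rho)\to R$ is dominant, then $\tau_w$ restricts to a submersion from an open subset of full measure of $F_w^K(\rho)$ to $R_K^*$.\qed
\end{lemma}

\section{The exceptional set}\label{exceptional}

We now prove the first theorem announced in the introduction.

\subsection{The finiteness theorem}

\begin{theor}\label{main}
Let $\Escr$ be the set of all $\rho\in R$ whose $\Gamma$-orbit is not Zariski dense in $R$. Then:
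\begin{itemize}
\item[(i)] $\Escr$ is a proper Zariski closed subset of $R$;
\item[(ii)] the orbit of $\rho\in R_K$ is dense in $R_K$ if and only if $\rho\notin\Escr$;
\item[(iii)] $\mu_0$ is the only $\Gamma$-invariant Borel probability measure on $R_K$ vanishing on $\Escr\cap R_K$.
\end{itemize}
\end{theor}

The proof rests on Lemma~\ref{key} below. Fix a handle $(a,b)$, an integer $q\geq1$ as in Lemma~\ref{torsion} for all the groups $G_i$, and a sequence $w=(m_1,\dots,m_k)$ as in Lemma~\ref{dominant}. Choose a finite set $\Hscr$ of handles containing $(a,ba^j)$ for $0\leq j\leq q$ and the handles of $m_1,\dots,m_k$. Let $\Lscr\subset\pi$ be the set of their entries. Enlarging $\Hscr$, we can assume that every element of $\Lscr$ is joined to $a$ by a chain in $\Lscr$ whose consecutive terms either form a handle of $\Hscr$ or are conjugate up to inversion.

By Section~\ref{open} and \eqref{onto}, there is a non-empty Zariski open set $\Omega\subset R^*$ such that, for all $\rho\in\Omega$:
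\begin{itemize}
\item[(1)] $\rho(x)$ is regular for all $x\in\Lscr$;
\item[(2)] the Killing form pairs $\ft_{\rho(x)}$ and $\ft_{\rho(y)}$ non-degenerately for all $(x,y)\in\Hscr$;
\item[(3)] the pair $(\rho(a),\rho(b))$ is as in Lemma~\ref{holonomy};
\item[(4)] for each $i$, some $\rho(ba^j)$ with $0\leq j\leq q$ has infinite order in $G_i$;
\item[(5)] $\tau_w:F_w(\rho)\to R$ is dominant.
\end{itemize}
For each handle, the open condition (2) is non-empty because it holds when $\rho(x)=\rho(y)$ is regular.

\begin{lemma}\label{key}
A Zariski closed $\Gamma$-invariant subset of $R$ meeting $\Omega$ is equal to $R$. A closed $\Gamma$-invariant subset of $R_K$ meeting $\Omega$ is equal to $R_K$.
\end{lemma}

\begin{proof}
We prove both claims together, denoting the subset by $C$. In the first case, manifolds are complex analytic and subgroups of $T$ carry the Zariski topology. In the second case, manifolds are real analytic and all tori are replaced with their intersections with $K$, in the usual topology.

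Let $M$ be an analytic submanifold of $\Omega$ contained in $C$ and having the largest possible dimension. Shrinking $M$, we can assume that it is connected and that
$$
\rho(x)=h_x(\rho)\,\theta_x(\rho)\,h_x(\rho)^{-1}
$$
for all $x\in\Lscr$ and all $\rho$ near $M$, where $h_x,\theta_x$ are analytic functions of $\rho(x)$ only. Let $S_x$ be the smallest closed subgroup of $T$ containing $\theta_x(M)$, and set
$$
\fs_x(\rho)=\Ad_{h_x(\rho)}(\operatorname{Lie}S_x)\subset\ft_{\rho(x)}.
$$
The dimension of $S_x$ is unchanged if $x$ is conjugated or inverted, since $\theta_x$ then changes by a fixed element of the Weyl group and possibly an inversion.

\emph{Step 1: the twists by $S_x$ are tangent to $M$.} Let $m$ be a marking with $x=a_m\in\Lscr$. The group $S_x$ has countably many proper closed subgroups, and the preimage of each of them under $\theta_x$ is a proper analytic subset of $M$. Hence, for a dense set of $\rho\in M$, the powers of $\theta_x(\rho)$ are dense in $S_x$. By \eqref{dehn}, for these $\rho$,
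$$
\tau_m\big(\rho,h_x(\rho)\,z\,h_x(\rho)^{-1}\big)\in C\quad\text{for all } z\in S_x.
$$
By continuity, this holds for all $\rho\in M$. Take $z=\exp(sX)$ with $X\in\operatorname{Lie}S_x$. As the twist preserves $\rho(x)$, we obtain a local flow near $M$ which carries $M$ into $C$. Its vector field is tangent to $M$: otherwise, it would sweep out a submanifold of $C\cap\Omega$ of dimension $\dim M+1$. So, this flow locally preserves $M$.

\emph{Step 2: transport.} Let $(x,y)$ be a handle with $x,y\in\Lscr$. Along the flow of Step 1, the logarithmic derivative of $\rho(y)$ is $\Ad_{h_x}(X)$. On the other hand, the form $\theta_y^{-1}d\theta_y$ takes values in $\operatorname{Lie}S_y$ on the vectors tangent to $M$. Formula \eqref{eigen} gives
\begin{equation}\label{transport}
E_{\rho(y)}\big(\fs_x(\rho)\big)\subset\fs_y(\rho)\quad\text{for all }\rho\in M.
\end{equation}
The same holds with $x$ and $y$ exchanged. By (2), the inclusion \eqref{transport} is an equality and $\dim S_x=\dim S_y$ whenever $(x,y)\in\Hscr$.

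\emph{Step 3: all the groups $S_x$ are maximal tori.} Fix $\rho\in M$. By \eqref{transport}, the space $\fs_a(\rho)$ is stable under $E_{\rho(a)}E_{\rho(b)}$ and $E_{\rho(a)}E_{\rho(ba)}$. By (3), applied to its complexification in the compact case, it is the sum of the spaces $\ft_{\rho(a)}\cap\fg_i$ over some set $I$ of indices. Step 2 then implies that $\fs_{ba^j}(\rho)\subset\bigoplus_{i\in I}\fg_i$ for $0\leq j\leq q$. If $i\notin I$, then all the groups $S_{ba^j}$ have finite image in $G_i$, which contradicts (4). Thus $S_a$ is the whole maximal torus. By Step 2 and the choice of $\Hscr$, so is $S_x$ for every $x\in\Lscr$.

\emph{Step 4: conclusion.} By Steps 1 and 3, the map $\tau_w$ carries a neighborhood of $(1,\dots,1)$ in $F_w(\rho)$, respectively in $F_w^K(\rho)$, into $M$. In the first case, this neighborhood is Zariski dense in $F_w(\rho)$, and (5) gives $C=R$. In the second case, Lemma~\ref{real} shows that $C$ has an interior point in $R_K$. Then $C$ contains a point with dense orbit, and $C=R_K$.
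\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By Lemma~\ref{key}, every point of the open set $\Gamma\cdot\Omega$ has a Zariski dense orbit. The complement of this set is closed, invariant and distinct from $R$. Hence it is equal to $\Escr$. This proves (i), and (ii) follows in the same way from the second claim of the lemma.

Let $\mu$ be a measure as in (iii), viewed as a measure on $R$. We claim that $\mu$ vanishes on all proper subvarieties. If not, choose a proper irreducible subvariety $Y$ of minimal dimension with $\mu(Y)>0$. Distinct translates of $Y$ meet in sets of measure zero, so there are only finitely many of them. Then $Y\subset\Escr$, a contradiction.

Fix a marking $m$. The claim and \eqref{onto} imply that, for $\mu$-almost all $\rho$, the element $\rho(a_m)$ is regular and is not conjugate into the kernel of any non-trivial character of $T$. Its powers are then equidistributed in $T_{\rho(a_m)}\cap K$. Averaging over the powers of $D_m$, we obtain
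$$
\int f\,d\mu=\iint f\big(\tau_m(\rho,z)\big)\,dz\,d\mu(\rho)
$$
for any continuous $f$, where $dz$ is the Haar probability measure of this torus. Applying this to $m_k,\dots,m_1$ gives $\mu=\int(\tau_w)_*\nu_\rho\,d\mu(\rho)$, where $\nu_\rho$ is a smooth measure on $F^K_w(\rho)$. Almost every $\rho$ lies in $\Omega$. By Lemma~\ref{real}, $\mu$ is absolutely continuous with respect to $\mu_0$. Ergodicity yields $\mu=\mu_0$.\qed

\subsection{Consequences for moduli spaces}

Call a subvariety of the moduli space $R/\!/G$ \emph{periodic} if it is irreducible, proper, and invariant under a finite index subgroup of the mapping class group.

\begin{corol}
The points of $R/\!/G$ with Zariski dense orbit form a non-empty Zariski open set. There are finitely many maximal periodic subvarieties, and they contain all the others. The union of the finite orbits is not Zariski dense. Finally, for any metric defining the topology of $R_K/K$, there is $\varepsilon>0$ such that every $\varepsilon$-dense orbit in $R_K/K$ is dense.
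\end{corol}

\begin{proof}
The closed set $\Escr$ is invariant under conjugation by $G$, so its image $\Escr'$ in $R/\!/G$ is closed. It is a proper subset, because the general fiber of $R\to R/\!/G$ is one conjugacy class. The orbits outside $\Escr'$ are Zariski dense. Hence $\Escr'$ contains every periodic subvariety, and its irreducible components are the maximal ones. For the last claim, take a ball in $R_K/K$ disjoint from the image of $\Escr\cap R_K$.
\end{proof}

\subsection{Remark}

Semisimplicity is needed. For $G=\CC^*$, the representations with finite image have finite orbits and are Zariski dense.

\section{From local systems to projective representations}\label{construction}

We construct a family of representations of $\pi$ parametrized by an algebraic torus.

\subsection{The parameter space}

Let $p:\cov\to\Sigma$ be the regular covering with group $H_1(\Sigma;\ZZ/2)$. Its degree is $d=4^g$. Set $\Sigma^\circ=\cov\setminus p^{-1}(\ast)$. Let $\Tscr$ be the set of characters $\chi:H_1(\Sigma^\circ)\to\CC^*$ taking the value $-1$ on the small loop around each puncture. Since $d$ is even, $\Tscr$ is non-empty. It is a coset of the torus $\Hom(H_1(\cov),\CC^*)$, of dimension $2+d(2g-2)$. The unitary characters in $\Tscr$ form a coset $\Tscr_1$ of the maximal compact subgroup of this torus.

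For $\chi\in\Tscr$, the character $\chi^2$ factors through $H_1(\cov)$. We call $\chi$ \emph{generic} if $\chi^2$ is injective on $H_1(\cov)$. Almost all points of $\Tscr_1$ are generic.

Let $L_\chi$ be the local system of rank one defined by $\chi$, and set $V_\chi=H_1(\Sigma^\circ;L_\chi)$. Computing the Euler characteristic, we find
$$
\dim V_\chi=N=4^g(2g-1).
$$
As the monodromy around each puncture is non-trivial, $V_\chi$ coincides with the locally finite homology $H_1^{\mathrm{lf}}(\Sigma^\circ;L_\chi)$. Thus an arc between punctures, equipped with a section of $L_\chi$, represents a vector of $V_\chi$. By Poincar\'e duality, the intersection pairing $V_\chi\times V_{\chi^{-1}}\to\CC$ is non-degenerate.

\subsection{The representations}

The covering $p$ is characteristic. Hence the lifts of the elements of $\Gamma$ form a group $\widetilde\Gamma$ of mapping classes of $\Sigma^\circ$ which maps onto $\Gamma$ and acts on $\Tscr$. Consider the point-pushing homomorphism $\pi\to\Gamma$. The image of $x\in\pi$ is the end of an isotopy of $\Sigma$ starting at the identity. Lifting this isotopy to $\cov$, we obtain a homomorphism $P:\pi\to\widetilde\Gamma$ such that
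\begin{equation}\label{natural}
\tilde f\,P(x)\,\tilde f^{-1}=P(f(x))
\end{equation}
for any $\tilde f\in\widetilde\Gamma$ lifting $f\in\Gamma$.

The key observation is that \emph{$P(x)$ fixes every $\chi\in\Tscr$}. Indeed, for a cycle $v$ in $\Sigma^\circ$, the track of $v$ under the isotopy expresses $P(x)v-v$ as a combination of loops around the punctures. The sum of the coefficients is, up to sign, the intersection number of $p_*v$ with $x$. It is even because $p_*v\in2H_1(\Sigma)$.

Therefore $P(x)$ is covered by an automorphism of $L_\chi$, unique up to a scalar. Its action in homology defines a representation
$$
\rho_\chi:\pi\longrightarrow\PGL(V_\chi).
$$
Retracting $\Sigma^\circ$ onto a finite graph, we see that the spaces $V_\chi$ form an algebraic vector bundle over $\Tscr$ and that $\rho_\chi$ depends algebraically on $\chi$. So, we obtain a morphism
$$
\Phi:\Tscr\longrightarrow X_N=\Hom(\pi,\PGL_N)/\!/\PGL_N,\quad\chi\longmapsto[\rho_\chi].
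$$
By \eqref{natural}, it is equivariant with respect to $\widetilde\Gamma\to\Gamma$.

\subsection{The action of a simple loop}

Let $x\neq1$ be represented by a simple loop, with a thin annular neighborhood $A$. By a \emph{lift} of $x$ we mean a component $c$ of the preimage of this loop in $\cov$. It has degree $k=2$ if $x$ is non-separating and $k=1$ otherwise. Let $A_c$ be the corresponding component of $p^{-1}(A)\cap\Sigma^\circ$. This is an annulus with $k$ punctures. Its boundary curves $c_+,c_-$, oriented as $c$, satisfy $\chi(c_+)=(-1)^k\chi(c_-)$. We set
$$
s_c=\chi(c_\pm)^{2/k},\quad\text{so that}\quad s_c^k=\chi^2(c).
$$

\begin{lemma}\label{lifts}
Any three distinct lifts of $x$ are linearly independent in $H_1(\cov;\QQ)$. The lifts of all non-separating simple loops span $H_1(\cov;\QQ)$.
\end{lemma}

\begin{proof}
Consider the graph dual to the system of lifts of $x$. If $x$ is non-separating, it has two vertices joined by $d/2\geq8$ edges. If $x$ cuts $\Sigma$ into pieces of genera $g_1,g_2\geq1$, it is the complete bipartite graph with parts of sizes $4^{g_1}$ and $4^{g_2}$. In both cases it stays connected when three edges are removed. This proves the first claim.

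Decomposing $H_1(\cov;\QQ)$ under the deck group, we see that it is spanned by the transfers from $\Sigma$ and from the anti-invariant homology of the connected double covers of $\Sigma$. For such a double cover, choose a marking in which only the first generator does not lift to a loop. The anti-invariant homology is spanned by the differences of the two lifts of $a_i$ and of $b_i$, for $i\geq2$. The second claim follows.
\end{proof}

For generic $\chi$, any three of the numbers $s_c$ attached to $x$ are therefore multiplicatively independent. In particular, they are distinct and are not roots of unity. The curves $c_\pm$ are then acyclic for $L_\chi$, and the Mayer--Vietoris sequence gives
\begin{equation}\label{split}
V_\chi=U_0\oplus\bigoplus_cU_c,\qquad U_c=H_1(A_c;L_\chi),
\end{equation}
where $U_0$ is the homology of the complement of the $A_c$. Here $\dim U_c=k$ and $\dim U_0=N-d>1$. The projection $\Pi_c:V_\chi\to U_c$ is the restriction of locally finite cycles to the interior of $A_c$. The projections $\Pi_c$ for $\chi$ and for $\chi^{-1}$ are adjoint with respect to the intersection pairing.

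\begin{lemma}\label{spectrum}
For generic $\chi$, the element $\rho_\chi(x^2)$ is represented by an operator $u_x$ equal to $1$ on $U_0$ and to $s_c^{\,\epsilon}$ on each $U_c$. The sign $\epsilon=\pm1$ depends only on the orientation conventions.
\end{lemma}

\begin{proof}
Pushing along $x$ is a product of opposite Dehn twists about the two components of $\partial A$. Hence $P(x^2)$ is the product over all $c$ of the $(2/k)$-th powers of opposite Dehn twists about $c_+$ and $c_-$. It is the identity outside thin collars of these curves. An automorphism of $L_\chi$ covering it is thus a scalar on each complementary component of the collars. This scalar is multiplied by $s_c^{\,\epsilon}$ when we enter $A_c$ through $c_+$, and by $s_c^{-\epsilon}$ when we leave it through $c_-$. As $\Sigma^\circ$ is connected, the scalar is the same on all components outside the $A_c$, and we normalize it to be $1$.
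\end{proof}

\section{An exotic invariant subvariety}\label{study}

We determine the image and the orbit of $\rho_\chi$ for generic $\chi$.

\subsection{Statement}

\begin{theor}\label{exotic}
Let $g\geq2$ and $N=2n=4^g(2g-1)$.
\begin{itemize}
\item[(i)] The morphism $\Phi$ is finite. Its image $Z$ is an irreducible closed subvariety of $X_N$ of dimension $2+4^g(2g-2)$, invariant under the mapping class group.
\item[(ii)] For generic $\chi\in\Tscr$, the image of $\rho_\chi$ is Zariski dense in $\PGL_N$.
\item[(iii)] For generic $\chi\in\Tscr_1$, the image of $\rho_\chi$ is dense in $\PU(n,n)$, and every simple loop is sent into a compact subgroup. The closure of the orbit of $[\rho_\chi]$ is the compact set $\Phi(\Tscr_1)$, and its Zariski closure is $Z$.
\end{itemize}
\end{theor}

All components of $X_N$ have dimension $(2g-2)(N^2-1)>\dim Z$. Hence the orbits in (iii) are neither finite nor Zariski dense in a component.

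\subsection{Irreducibility}

Fix a generic $\chi$ and set $V=V_\chi$. Let $H\subset\GL(V)$ be the preimage of the Zariski closure of $\rho_\chi(\pi)$, and let $H^0$ be its identity component.

\begin{lemma}\label{irreducible}
The group $H^0$ acts irreducibly on $V$.
\end{lemma}

\begin{proof}
Let $\Ascr\subset\End(V)$ be the algebra spanned by $H^0$. For any simple loop $x\neq 1$, a positive power of $u_x$ lies in $H^0$, and its eigenspaces are the summands of \eqref{split}. So, all the projections $\Pi_c$ belong to $\Ascr$.

We first show that $\Pi_c\Ascr\Pi_c$ acts irreducibly on the plane $U_c$ when $c$ is a lift of a non-separating loop $x$. Let $y_0,y_1$ be the punctures of $A_c$. Let $l_i$ and $r_i$ be arcs going from $y_i$ to the left and to the right boundary curves of $A_c$. These four arcs cut the interior of $A_c$ into two open discs. Equip the arcs with the sections induced by a non-zero section of $L_\chi$ on the first disc. Since the monodromy around each puncture is $-1$, the locally finite homology $U_c$ is generated by the four arcs subject to the relations
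$$
l_0-r_0=l_1-r_1,\qquad s\,(l_0+r_0)=l_1+r_1,
$$
where $s=s_c^{\pm1}$. Up to sign, the $2\times2$ minors of this system take the values $2$, $2s$, $1+s$ and $1-s$. None of them vanishes. Hence $l_0,r_0,l_1,r_1$ span four distinct lines in $U_c$. The same holds for the corresponding vectors $l'_0,r'_0,l'_1,r'_1$ with coefficients in $L_{\chi^{-1}}$.

Choose a non-contractible separating simple loop meeting $x$ only at $\ast$ and approaching $x$ from the left. Let $e$ be its lift through $y_i$. It is an arc from $y_i$ to itself, and it represents a vector of the line $U_e$. Its restriction to $A_c$ consists of two copies of $l_i$ with opposite orientations. Thus $\Pi_c(e)$ is a non-zero multiple of $(1-t)\,l_i$, where $t^2=s_e^{\pm1}\neq1$. The same computation applies to $\chi^{-1}$. By adjointness, $\Pi_c\Pi_e\Pi_c$ restricts to an operator of rank one on $U_c$, with image $\CC l_i$ and with kernel orthogonal to $l'_i$. A loop approaching $x$ from the right gives similar operators for $r_0$ and $r_1$.

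We have obtained four operators of rank one with pairwise distinct images and pairwise distinct kernels. A line in $U_c$ stable under such an operator is its image or its kernel, so no line is stable under more than two of them. This proves the irreducibility of $U_c$.

Now represent the generators of a marking by simple loops meeting only at $\ast$, and let $c$ run over their lifts. These lifts form the $1$-skeleton of a cell decomposition of $\cov$ with vertex set $p^{-1}(\ast)$. The edges span the locally finite homology, so that $V=\sum_cU_c$. Applying this to $\chi^{-1}$, we also get $\bigcap_c\Ker\Pi_c=0$. Hence a non-zero $\Ascr$-submodule $V'\subset V$ has a non-zero projection to some $U_c$, and so contains this $U_c$.

Let $c'\neq c$ be another of these lifts meeting $c$. They have exactly one common vertex, since distinct generators have distinct classes modulo $2$. An edge of $c$ therefore restricts in $A_{c'}$ to one of the four arcs considered above. Thus $\Pi_{c'}(U_c)\neq0$ and $U_{c'}\subset V'$. The $1$-skeleton is connected, so $V'=V$.
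\end{proof}

\subsection{Proof of Theorem~\ref{exotic}}

(i) By Lemma~\ref{spectrum}, the functions $s_c$ and $s_c^{-1}$ on $\Tscr$ are roots of the characteristic polynomial of $\Ad\rho_\chi(x^2)$. This holds for generic $\chi$, hence identically. So, they are integral over $\Phi^*\CC[X_N]$. By the second claim of Lemma~\ref{lifts}, the algebra $\CC[\Tscr]$ is integral over the subalgebra generated by these functions. Hence $\Phi$ is finite, and (i) follows from its equivariance.

(ii) Let $\fh$ be the Lie algebra of $H$. Take a separating simple loop $x\neq1$, so that all the $U_c$ in \eqref{split} are lines. Since any three of the $s_c$ are multiplicatively independent, $\Hom(U_0,U_c)$ is the full eigenspace of $\Ad u_x$ in $\End(V)$ for the eigenvalue $s_c^{\,\epsilon}$. The space $\fh$ is stable under $\Ad u_x$, and it does not preserve $U_0$ by Lemma~\ref{irreducible}. Therefore $\fh$ contains a non-zero element of some $\Hom(U_0,U_c)$. Its exponential is a transvection in $H^0$.

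By Lemma~\ref{irreducible}, $\fh$ is the sum of the scalars and an irreducible semisimple Lie algebra $\fh'$. An irreducible semisimple Lie subalgebra of $\End(V)$ normalized by a transvection is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, see \cite[Theorem 1.4]{Ka1}. Suppose that $\fh'=\mathfrak{sp}(V)$. Then $u_x$ is a symplectic similitude, so its spectrum, with multiplicities, is stable under $\lambda\mapsto\kappa/\lambda$ for some $\kappa$. The only multiple eigenvalue is $1$, whence $\kappa=1$. But $s_c^{-\epsilon}$ is not an eigenvalue. This contradiction shows that $H=\GL(V)$.

(iii) For $\chi\in\Tscr_1$, the intersection pairing multiplied by $\sqrt{-1}$ is a non-degenerate Hermitian form on $V_\chi$. It is preserved by the unitary automorphisms of $L_\chi$ covering $P(\pi)$. If $\chi$ takes values in $\{\pm1\}$, this form comes from a real symplectic form and has signature $(n,n)$. As $\Tscr_1$ is connected, the signature is always $(n,n)$. Thus $\rho_\chi(\pi)\subset\PU(n,n)$.

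Let $\chi\in\Tscr_1$ be generic. By Lemma~\ref{spectrum}, the image of each non-contractible simple loop has infinite order and lies in a compact subgroup. So, the closure of $\rho_\chi(\pi)$ has a non-zero Lie algebra. This is an ideal by (ii), and the closure is the whole connected simple group $\PU(n,n)$.

It remains to show that the closure $C$ of $\widetilde\Gamma\cdot\chi$ is $\Tscr_1$. Let $\gamma$ be a non-separating simple closed curve in $\Sigma\setminus\{\ast\}$. Define an endomorphism of $H_1(\cov)$ by
$$
B_\gamma(v)=\sum_c(v\cdot c)\,c,
$$
where $c$ runs over the components of $p^{-1}(\gamma)$. Since $v\cdot B_\gamma(v)=\sum_c(v\cdot c)^2$, the kernel of $B_\gamma$ is the orthogonal of these components. The unitary characters of $H_1(\cov)$ vanishing on this kernel form a torus $J_\gamma$. The product of the Dehn twists about the curves $c$ belongs to $\widetilde\Gamma$, and its even powers carry $\chi$ to the characters $\chi\cdot(\chi^2\circ B_\gamma)^j$, $j\in\ZZ$. As $\chi$ is generic, $\chi^2\circ B_\gamma$ has the same kernel as $B_\gamma$, so its powers are dense in $J_\gamma$. Hence $\chi J_\gamma\subset C$.

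For any compact torus $J$ of characters, the generic points are dense in $\chi J$ by Baire's theorem. We can therefore iterate the argument and obtain $\chi J_{\gamma_1}\cdots J_{\gamma_l}\subset C$ for any such curves $\gamma_1,\dots,\gamma_l$. By Lemma~\ref{lifts}, these can be chosen so that $\bigcap_j\Ker B_{\gamma_j}=0$. Then $C=\Tscr_1$. Since $\Tscr_1$ is compact and Zariski dense in $\Tscr$, this completes the proof.\qed

\subsection{Remarks}

1. The characters of finite order are Zariski dense in $\Tscr$ and have finite orbits. So, the finite orbits are Zariski dense in $Z$. Thus Theorem~\ref{main}(i) does not extend to arbitrary invariant subvarieties, even to those containing a Zariski dense orbit of Zariski dense representations.

2. We have not listed the irreducible components of $\Escr$. By Theorem~\ref{exotic}, such a list must involve more than subgroups and finite orbits. The Hermitian forms in our examples are indefinite, and we do not know whether, for $g\geq3$, a dense representation in a compact simple group can have an orbit in $R_K/K$ which is neither finite nor dense.

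\end{document}
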